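\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
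\newcommand{\js}[2]{\Bigl(\frac{#1}{#2}\Bigr)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Primes $f(a,b^2)$ and $f(a,p^2)$]{A short proof of the asymptotic formulae for primes $f(a,b^2)$ and $f(a,p^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Xiao's asymptotic formulae for primes $f(a,b^2)$ and $f(a,p^2)$, where $f$ is an irreducible binary quadratic form, definite or indefinite. These contain the theorems of Friedlander and Iwaniec on $a^2+b^4$ and of Heath-Brown and Li on $a^2+p^4$. We use no result from any of the three papers. Both formulae come from one theorem, in which $b$ runs over an arbitrary set.
\end{abstract}

\maketitle

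\section{Introduction}

Few polynomials whose values form a thin set are known to represent infinitely many primes. The first was $a^2+b^4$, for which Friedlander and Iwaniec \cite{FI1} obtained an asymptotic formula. Heath-Brown \cite{HB} then treated $a^3+2b^3$, and with Moroz \cite{HBM} passed to general binary cubic forms.

One may also ask that a variable be prime. Fouvry and Iwaniec \cite{FouI} counted the primes $a^2+p^2$, and Lam, Schindler and Xiao \cite{LSX} extended their result to positive definite forms. Heath-Brown and Li \cite{HBL} counted the primes $a^2+p^4$ by comparing them with the primes $a^2+p^2$. More recently Merikoski \cite{Mer} has studied $a^2+b^2\le X$ with $b$ in a general sparse set, but that set must have more than $X^{2/5}$ elements, which excludes the squares.

Xiao \cite{X} extended both \cite{FI1} and \cite{HBL} to general binary quadratic forms. His argument imports much of \cite{HBL}, which in turn relies on the second half of \cite{FI1}. We know of no shorter route in the literature. The purpose of this paper is to prove his two main theorems directly.

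Throughout, $f(x,y)=f_2x^2+f_1xy+f_0y^2\in\bZ[x,y]$ is primitive, irreducible, and either positive definite or indefinite, and $f(x,1)\not\equiv x(x+1)\pmod 2$. Put
\[
\cR(X)=\{(x,y)\in\bR^2: y>0,\ 0<f(x,y^2)\le X\},
\]
with the further condition $y\le X^{1/4}$ when $f$ is indefinite. Its area is $\fS_fX^{3/4}$ for a constant $\fS_f>0$. Let $\rho(d)$ be the number of roots of $f(x,1)$ modulo $d$, let $\chi_f$ be the Kronecker symbol of $\disc f$, and define the positive constants
\[
\kappa_f=\prod_p\Bigl(1-\frac{\chi_f(p)}{p}\Bigr),\qquad
\nu_f=\prod_p\Bigl(1-\frac{\rho(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\]

\begin{theorem}\label{T1}
The number of integer points $(a,b)\in\cR(X)$ with $f(a,b^2)$ prime is
\[
\frac{\kappa_f\fS_fX^{3/4}}{\log X}\Bigl(1+O\Bigl(\frac{\log\log X}{\log X}\Bigr)\Bigr).
\]
\end{theorem}

\begin{theorem}\label{T2}
The number of integer points $(a,p)\in\cR(X)$ with $p$ and $f(a,p^2)$ both prime is
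\[
\frac{4\nu_f\fS_fX^{3/4}}{(\log X)^2}\Bigl(1+O\Bigl(\frac{\log\log X}{\log X}\Bigr)\Bigr).
\]
\end{theorem}

\begin{remark}
These are Theorems 1.1 and 1.2 of \cite{X}, with the same hypotheses and error terms. For definite $f$ both signs of $b$ are allowed there, which doubles the count and the area. The preprint of \cite{X} displays one and the same arithmetic constant in the two theorems, and we have corrected this. For $f=x^2+y^2$ our constants are those of \cite{FI1} and \cite{HBL}.
\end{remark}

We deduce both theorems from a more general one. Let $\iota(b;X)$ be the measure of $\{x:(x,b)\in\cR(X)\}$. The singular series of the polynomial $f(x,b^2)$ is
\[
\fs(b)=\one_{(b,f_2)=1}\prod_{p\nmid b}\Bigl(1-\frac{\rho(p)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-1}.
\]

\begin{theorem}\label{T3}
Let $A>0$. Uniformly for all sets $\cB$ of positive integers, the number of integer points $(a,b)\in\cR(X)$ with $b\in\cB$ and $f(a,b^2)$ prime is
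\[
\Bigl(1+O_A\Bigl(\frac{\log\log X}{\log X}\Bigr)\Bigr)\frac1{\log X}\sum_{b\in\cB}\fs(b)\iota(b;X)+O_A\Bigl(\frac{X^{3/4}}{(\log X)^A}\Bigr).
\]
\end{theorem}

\subsection{Sketch of the proof and comparison with earlier work}

The outline is that of Friedlander and Iwaniec. One must bound a bilinear form in $w,z\in\bZ^2$ supported where the determinant $w\wedge z$ is a square. Cauchy's inequality leads to a congruence $k_2^2\equiv ck_1^2\pmod\Delta$, where $\Delta=z_1\wedge z_2$ and $z_2\equiv cz_1\pmod\Delta$. Following Heath-Brown and Li, we detect it with characters $\chi$ and use the large sieve when $\chi^2$ has large conductor. What remains is essentially the sum of the Jacobi symbols $(\frac cd)$ over $de=|\Delta|$. Small $d$ calls for a Siegel--Walfisz theorem and, as discovered in \cite{FI1}, small $e$ calls for cancellation in a spin symbol. We depart from the earlier proofs in four places.

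\begin{enumerate}
\item When $d$ and $e$ are both large we apply Cauchy's inequality a second time. The same congruence reappears, now weighted by $(\frac{e_2}{d_1})(\frac{e_1}{d_2})$, and the simplest bilinear estimate for Jacobi symbols finishes the argument. This replaces the flipping and enlarging of moduli in \cite[\S\S11--14]{FI1}.

\item The symbol $(\frac c\Delta)$ is invariant under $\mathrm{SL}_2(\bZ)$ and satisfies a three-term relation, which is Hilbert reciprocity for a conic. This one relation both produces the spin and describes its behaviour under multiplication, in every quadratic field and every basis. We need neither ideal numbers nor the family of Jacobi--Kubota symbols of \cite{X}.

\item One count of the bases of a lattice lying in a convex set controls the degenerate terms in both applications of Cauchy's inequality.

\item Primes are detected by Vaughan's identity with a smooth cut-off. There is no Buchstab iteration and no comparison sequence. In particular the theorem on primes $f(a,p)$ in \cite[Theorem 1.3]{X} is not needed, and we do not reprove it. All the oscillation comes from the M\"obius function, so nothing has to be assumed about $\cB$.
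\end{enumerate}

The Type I estimate follows \cite{FouI,FI2}. The use of linear and bilinear sums for the spin, including the device with H\"older's inequality in Lemma \ref{osc}, is from \cite{FI1}; see also \cite{FIMR}. Apart from textbook material we quote three results: the large sieve for roots of a quadratic congruence \eqref{roots}, the Siegel-type zero-free region for Hecke $L$-functions \eqref{zfr}, and Landreau's inequality for the divisor function.

\subsection{Organization of the paper}

Section \ref{sieve} deduces the theorems from a Type I and a Type II estimate. Section \ref{algebra} reduces the Type II estimate to Proposition \ref{det}, which concerns only $\bZ^2$, and Proposition \ref{mob}, which concerns only the M\"obius function. The Type I estimate is proved in Section \ref{secI}, Proposition \ref{det} in Sections \ref{prelim}--\ref{real}, and Proposition \ref{mob} in Section \ref{chars}.

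\subsection*{Notation}

We take $X$ large and write $\cL=\log X$ and $\ee(x)=\exp(2\pi ix)$. Implied constants may depend on $f$, $A$ and $\ep$, and are ineffective. Several parameters will be fixed powers of $\cL$, chosen one after another. An exponent $O(1)$ may depend on those already chosen, while an exponent $C$ never does.

A smooth function on a fixed box in $\bR^n$ is \emph{tame} if its derivatives of each order $j\ge0$ are $\ll_j\cL^{O_j(1)}$. Our tame functions are always tame on a larger box as well. Multiplying by a cut-off and expanding in a Fourier series, we may therefore write them as
\begin{equation}\label{sep}
\sum_\xi c_\xi\,\ee(\xi\cdot x),\qquad c_\xi\ll\cL^{O(1)}(1+|\xi|)^{-n-2},
\end{equation}
with $\xi$ in a fixed lattice. We call this \emph{separating variables}.

\section{The sieve}\label{sieve}

The hypotheses on $f$ give $\rho(2)\le1$, $\rho(p)\le2$ and $\rho(p^j)\ll1$. Also $\rho(p)=1+\chi_f(p)$ if $p\nmid f_2$, and $\rho(p)=\chi_f(p)$ if $p\mid f_2$.

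\begin{proof}[Deduction of Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}]
We have $\fs=\nu_f\cdot(1*h)$, where $h$ is multiplicative and supported on square-free numbers, with $h(p)=-1$ for $p\mid f_2$ and $h(p)=(\rho(p)-1)/(p-\rho(p))$ otherwise. Hence
\begin{equation}\label{mean}
\sum_{b\le x}\fs(b)=\nu_f\prod_p\Bigl(1+\frac{h(p)}p\Bigr)x+O(x^{1/2})=\kappa_fx+O(x^{1/2}),
\end{equation}
and $\fs(p)=\nu_f+O(1/p)$. Moreover $\iota(b;X)=X^{1/2}\iota(bX^{-1/4};1)$, and $\iota(\cdot\,;1)$ has bounded support, bounded variation and integral $\fS_f$. Take $\cB$ to be the positive integers or the primes, and sum by parts using \eqref{mean} or the prime number theorem.
\end{proof}

We turn to Theorem \ref{T3}. The $b$ with $(b,f_2)>1$ contribute $O(X^{1/4})$ prime values, and pairs with $(a,b)>1$ contribute none. So we assume that each $b\in\cB$ is coprime to $f_2$ and is the ordinate of a point of $\cR(X)$; in particular $b\ll X^{1/4}$. For $1\le n\le X$ put
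\[
a_n=\#\{(a,b):b\in\cB,\ (a,b)=1,\ f(a,b^2)=n\}\ll X^\ep.
\]
Let $\omega$ be a real tame function supported in $[0,1]$, and put
\[
\Omega_b(x)=\omega\Bigl(\frac{f(x,b^2)}X\Bigr),\qquad
M_b=\frac{\varphi(b)}b\int\Omega_b(x)\,dx,\qquad
g_b(d)=\one_{(d,b)=1}\frac{\rho(d)}d.
\]

\begin{proposition}[Type I estimate]\label{typeI}
For $1\le D\le X$,
\[
\sum_{d\le D}\Bigl|\sum_{d\mid n}a_n\omega(n/X)-\sum_{b\in\cB}g_b(d)M_b\Bigr|\ll D^{1/2}X^{3/8}\cL^{O(1)}.
\]
\end{proposition}

\begin{proposition}[Type II estimate]\label{typeII}
For every $A$ there is a $B$ such that, if $X^{1/4}\cL^B\le Y\le X^{1/2}\cL^{-B}$ and $Y'\le2Y$, then
\[
\sum_m\Bigl|\sum_{Y<n\le Y'}\mu(n)a_{mn}\omega(mn/X)\Bigr|\ll X^{3/4}\cL^{-A}.
\]
\end{proposition}

The rest of this section deduces Theorem \ref{T3} from these. Take $0\le\omega\le1$, supported in $[\cL^{-2A},1]$ and equal to $1$ on $[2\cL^{-2A},1-\cL^{-2A}]$. Put $\fh_b=\prod_p(1-g_b(p))(1-1/p)^{-1}$, so that $\fh_bM_b=\fs(b)\int\Omega_b$. It suffices to show that
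\begin{equation}\label{goal}
\sum_n\Lambda(n)a_n\omega(n/X)=\Bigl(1+O\Bigl(\frac{\log\cL}\cL\Bigr)\Bigr)\sum_{b\in\cB}\fh_bM_b+O(X^{3/4}\cL^{-A}).
\end{equation}
Indeed, for each $b$ the smoothing affects only $O(1)$ intervals of $a$, of length $O(X^{1/2}\cL^{-A})$. Higher prime powers contribute $O(X^{1/2+\ep})$, and $\log n=\cL+O(\log\cL)$ in the sum.

\subsection{A smoothed Vaughan identity}

Fix a smooth compactly supported $\phi$ on $\bR$, equal to $1$ on $[0,0.3]$ and to $0$ on $[0.4,\infty)$. Put $\lambda(m)=\mu(m)\phi(\cL^{-1}\log m)$ and $\theta=\lambda*1$. Let $W$ be a large power of $\cL$. Split $\Lambda=\Lambda_1+\Lambda_2+\Lambda_3$ according to the ranges
\[
n\le X^{1/2}W^{-2},\qquad X^{1/2}W^{-2}<n\le X^{1/2}W,\qquad n>X^{1/2}W.
\]
Only $\Lambda_3$ contributes to \eqref{goal}. Since $\Lambda_3=\mu*1*\Lambda_3$ and $\theta*\Lambda=\lambda*\log$,
\begin{equation}\label{vaughan}
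\Lambda_3=\lambda*\log-\lambda*(1*\Lambda_1)+(\mu-\lambda)*(1*\Lambda_3)-\theta*\Lambda_2.
\end{equation}
Sum this against $a_n\omega(n/X)$. In the first three terms let $m$ be the argument of $\lambda$ or $\mu-\lambda$. Then $m<X^{1/2}/W$, and the other factor is at most $\cL$. By Proposition \ref{typeII} and partial summation, the terms with $m>U=X^{1/4}W$ contribute $O(X^{3/4}\cL^{-A})$. This includes all of the third term.

For $m\le U$ we have $\lambda(m)=\mu(m)$, and we use Proposition \ref{typeI}. In the first term we write $\log(n/m)=\log n-\log m$ and note that $\omega(x)\log(xX)$ is tame. In the second term the moduli are at most $X^{3/4}/W$ and have coefficients at most $\cL$. The remainders therefore total $O(X^{3/4}W^{-1/2}\cL^{O(1)})$, with an exponent independent of $W$. This is acceptable.

For the main terms, let $g$ be multiplicative, with $g(p)\ll1/p$ for all $p$ and $g(p)=\rho(p)/p$ for $p\nmid k$. Then $\sum\mu(m)g(m)m^{-s}$ equals $\zeta(1+s)^{-1}L(1+s,\chi_f)^{-1}$ times an Euler product which converges absolutely and is $O(\tau(k))$ for $\Re s\ge-1/4$. The classical zero-free region gives, for every $A'$,
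\[
\sum_{m\le U}\mu(m)g(m)\ll\frac{\tau(k)}{\cL^{A'}},\qquad
-\sum_{m\le U}\mu(m)g(m)\log m=\prod_p\frac{1-g(p)}{1-1/p}+O\Bigl(\frac{\tau(k)}{\cL^{A'}}\Bigr).
\]
Apply this with $g=g_b$ in the first term of \eqref{vaughan}. In the second take $g(m)=g_b(mn)/g_b(n)$, for each prime power $n$ with $g_b(n)\ne0$; the other $n$ contribute nothing. The first three terms of \eqref{vaughan} thus give $\sum_b\fh_bM_b+O(X^{3/4}\cL^{-A})$. The next lemma completes the proof of \eqref{goal}.

\subsection{The terms near $X^{1/2}$}

We use the familiar fact that a smoothly truncated divisor sum is concentrated on almost primes; compare \cite{Poly}.

\begin{lemma}
We have
\[
\sum_{n,k}\Lambda_2(n)|\theta(k)|a_{nk}\omega(nk/X)\ll\frac{\log W}\cL\sum_{b\in\cB}\fh_bM_b+X^{0.73}.
\]
\end{lemma}

\begin{proof}
Write $\phi(x)=\int\tilde\phi(t)\exp(itx)\,dt$ with $\tilde\phi$ rapidly decreasing. Then
\[
|\theta(k)|\le\int|\tilde\phi(t)|\prod_{p\mid k}|1-p^{it/\cL}|\,dt.
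\]
Fix $t$ and the prime power $n$, and put $T=1000+|t|$ and $z=X^{1/T}$. The factor at $p$ is at most $\min(2,\log p/\log z)$. For $p<z$ put $u_p=\log p/\log z$, except that $u_p=1$ if $p\mid n$.

The fundamental lemma \cite[Lemma 6.3]{IK} supplies upper bound sieve weights $|\lambda_e^+|\le1$ for the primes below $z$, supported on square-free $e\le X^{1/10}$, such that $\sum_e\lambda_e^+g(e)\ll\prod_{p<z}(1-g(p))$ for every multiplicative $g$ with $0\le g(p)\le\min(2/p,2/3)$. Sift by a random set containing each $p<z$ independently with probability $1-u_p$. Taking expectations gives
\[
\prod_{p\mid k,\ p<z}u_p\le\sum_{e\mid k}\lambda_e^+\prod_{p\mid e}(1-u_p).
\]
Suppose that $k\le X$ has $r$ prime factors $p\ge z$ with $p\nmid n$. The product $d$ of the smallest $\lfloor r/10\rfloor$ of them satisfies $d\le X^{1/10}$ and $2^r\ll\tau(d)^{10}$. Hence
\[
\prod_{p\mid k}|1-p^{it/\cL}|\ll\sum_{de\mid k}\tau(d)^{10}\lambda_e^+\prod_{p\mid e}(1-u_p),
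\]
where $d\le X^{1/10}$ is square-free, coprime to $n$, and free of primes below $z$.

Sum this against $\Lambda_2(n)a_{nk}\omega(nk/X)$ by Proposition \ref{typeI}. The numbers $n,d,e$ are pairwise coprime and $nde\le X^{7/10}W$, so the remainder is $O(X^{0.73})$. Since $\sum_{p<z}u_p/p\ll1$, the main term is
\[
\ll\sum_{b\in\cB}M_b\sum_n\Lambda_2(n)g_b(n)\prod_{z\le p\le X}\Bigl(1+\frac{2^{11}}p\Bigr)\prod_{p<z}(1-g_b(p)).
\]
The sum over $n$ is $O(\log W)$ and the first product is $O(T^C)$. The second product is $O(\fh_b/\log z)$, because each tail of the product $\fh_b$ is at least the corresponding tail of $\nu_f$. As $\log z=\cL/T$, integrating over $t$ proves the lemma.
\end{proof}

\section{The multiplicative structure in terms of determinants}\label{algebra}

Let $X^{1/10}\le R\le X$ and $N=R^2$, and let $\cZ$ be the set of primitive $z\in\bZ^2$ with $|z|\le R$. For an integer $y\ne0$, let $(\frac xy)$ be the Jacobi symbol whose modulus is the odd part of $|y|$. The \emph{type} of $y$ is its sign together with its class in $\bQ_2^\times/\bQ_2^{\times2}$. The \emph{spin} of $z=(r,s)$ is $[z]=(\frac rs)$ if $z$ is primitive and $s\ne0$, and is $0$ otherwise.

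A \emph{cell} of modulus $q$ is the intersection of a residue class modulo $q\bZ^2$ with a convex set. For $\beta$ supported on $\cZ$, let $\|\beta\|_Q$ be the largest of the numbers
\[
\frac1N\Bigl|\sum_{z\in\cC}\beta(z)\Bigr|,\qquad\frac1N\Bigl|\sum_{z\in\cC'}\beta(z)[z]\Bigr|,
\]
where $\cC,\cC'$ are cells of modulus at most $Q$, and $s$ is non-zero and of constant type on $\cC'$. If $\cC$ is a cell of modulus $q$, partial summation over the half-planes $\xi\cdot z\le x$ gives
\begin{equation}\label{stable}
\|\beta(z)\one_\cC(z)\ee(\xi\cdot z/R)\|_Q\ll(1+|\xi|)\|\beta\|_{qQ}.
\end{equation}

\begin{proposition}\label{det}
For every $A$ there is a $B$ with the following property. Let $R\cL^B\le S\le R^3\cL^{-B}$. Let $\beta$ be supported on $\cZ$ and $h$ on the positive squares, with $|\beta|,|h|\le1$. Then
\[
\sum_{w\in\bZ^2,\ |w|\le S}\Bigl|\sum_z\beta(z)h(w\wedge z)\Bigr|^2\ll R^3S\bigl(\cL^{-A}+\cL^B\|\beta\|_{\cL^B}\bigr).
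\]
\end{proposition}

Let $K$ be the splitting field of $f$. Fix integral ideals $\fa$ representing its ideal classes, identify each with $\bZ^2$ by any basis, and put $q_0=2|\disc f|\prod\Nm\fa$. For $z\in\fa$ with $0<|z|\le R$ put
\[
\mu_\fa(z)=\mu(n)\one_{(n,q_0)=1},\qquad n=\Nm(z\fa^{-1}).
\]
This function is supported on $\cZ$.

\begin{proposition}\label{mob}
For every $A$ we have $\|\mu_\fa\|_{\cL^A}\ll\cL^{-A}$.
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{typeII}]
Moving the factor $(n,q_0)$ from $n$ to $m$ changes $Y$ by a bounded factor, so we may assume $(n,q_0)=1$. Replace the absolute values by signs $\alpha(m)$.

Write $f(x,y)=f_2\Nm(x+\vartheta y)$ with $\vartheta\in K$. By Gauss's lemma the fractional ideal $\fc=(1,\vartheta)$ has norm $1/|f_2|$. Thus $\fk=(a+\vartheta b^2)\fc^{-1}$ is an integral ideal of norm $|f(a,b^2)|$. The index $t$ of $\bZ+\bZ\vartheta$ in $\fc$ satisfies $t^2\disc K=\disc f$. If $(a,b)=1$, it follows that no rational prime $p\nmid q_0$ divides $\fk$, so each $n\mid\Nm\fk$ coprime to $q_0$ is the norm of exactly one divisor of $\fk$. Our sum is therefore
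\[
\sum_{b\in\cB}\sum_{(a,b)=1}\Omega_b(a)\sum_{\substack{\fm\fn=\fk,\ (\Nm\fn,q_0)=1\\Y<\Nm\fn\le Y'}}\alpha(\Nm\fm)\mu(\Nm\fn).
\]

Detect $(a,b)=1$ by $\sum_{e\mid(a,b)}\mu(e)$, and let $W$ be a large power of $\cL$. Landreau's inequality \cite{Lan} gives $\tau(n)^6\ll\sum_{d\mid n,\,d\le\sqrt n}\tau(d)^C$. Uniformly in $b$, the polynomial $f(x,b^2)$ has $O(p^{\lfloor j/2\rfloor})$ roots modulo $p^j$. Hence $\tau(f(a,b^2))^6$ has sum $O(X^{3/4}\cL^C)$ over $\cR(X)$. Only $O(X^{3/4}/W)$ pairs have $(a,b)>W$, and each has at most $\tau(f(a,b^2))^3$ choices of $e,\fn$. By Cauchy's inequality the terms $e>W$ are negligible. We fix $e\le W$.

Choose a fundamental domain for the units in $(K\otimes\bR)^\times$ consisting of one or two convex sectors, on which both conjugates of $z$ have size $\asymp|\Nm z|^{1/2}$. Then $\fn=z\fa^{-1}$ for a unique $\fa$ and a unique $z\in\fa$ in this domain, and $a+\vartheta b^2=wz$ with $w\in\fc\fa^{-1}$. Fix $\fa$. The ideal $\fm$ depends only on $w$, and
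\[
|z|\le R\asymp Y^{1/2},\qquad|w|\ll(X/Y)^{1/2}.
\]
The indicator function of the range of $z$ is a signed sum of those of $O(1)$ convex sets.

For general $w\in\fc\fa^{-1}$ and $z\in\fa$ write $wz=x+\vartheta y$. Then $tx$ and $ty$ are non-degenerate integral bilinear forms. The condition $x\in e\bZ$ is settled by fixing $w,z$ modulo $te$. We may embed $\fc\fa^{-1}$ in $\bZ^2$ so that $t^2y=w\wedge z$. The condition on $y$ is then detected by $h(w\wedge z)$, where $h$ is the indicator function of $\{(tb)^2:b\in\cB,\ e\mid b\}$.

Take a suitable $S\asymp(X/Y)^{1/2}$, and separate variables in $\omega(f_2\Nm(wz)/X)$, which is a tame function of $(w/S,z/R)$. We have $S/R\asymp X^{1/2}/Y$ and $R^3/S\asymp Y^2/X^{1/2}$, so Proposition \ref{det} applies. By Cauchy's inequality in $w$, \eqref{stable} and Proposition \ref{mob}, the total is smaller than $S(R^3S)^{1/2}\asymp X^{3/4}$ by any prescribed power of $\cL$, once $B$ is large enough.
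\end{proof}

\section{Type I estimates}\label{secI}

We use the large sieve of Balog, Blomer, Dartyge and Tenenbaum \cite[Proposition 3]{BBDT}. For any form $f$ of non-square discriminant and any complex $\alpha_n$, it states that
\begin{equation}\label{roots}
\sum_{D\le d\le2D}\ \sum_{f(\nu,1)\equiv0\,(d)}\Bigl|\sum_{n\le M}\alpha_n\ee\Bigl(\frac{\nu n}d\Bigr)\Bigr|^2\ll_f(D+M)\sum_n|\alpha_n|^2.
\end{equation}
In particular there are $O(D)$ pairs $(d,\nu)$.

\begin{proof}[Proof of Proposition \ref{typeI}]
Let $(af_2,b)=1$. Then $d\mid f(a,b^2)$ if and only if $a\equiv\nu b^2\pmod d$ for a root $\nu$, necessarily unique; if $(d,b)>1$, neither can happen. Remove the condition $(a,b)=1$ by M\"obius inversion and apply Poisson summation. With $d'=d/(d,e)$ this gives
\[
\sum_{d\mid n}a_n\omega(n/X)=\sum_e\mu(e)\sum_{b\in\cB,\ e\mid b}\ \sum_{f(\nu,1)\equiv0\,(d)}\ \sum_{h\in\bZ}\frac1{d'e}\widehat\Omega_b\Bigl(\frac h{d'e}\Bigr)\ee\Bigl(\frac{\nu hb^2/e}{d'}\Bigr).
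\]
As $\sum_{e\mid b}\mu(e)(d,e)/e=\one_{(d,b)=1}\varphi(b)/b$, the terms $h=0$ give $\sum_bg_b(d)M_b$.

For the other terms fix a square-free $e$. A modulus $d'$ and a root modulo $d'$ arise from $O(\tau(e)^2)$ pairs $(d,\nu)$, since a root has at most two lifts at each prime $p\mid e$ with $p\nmid\disc f$. Restrict to $D_1\le d'<2D_1$ and $H\le|h|<2H$, and put $H_0=D_1eX^{-1/2}$. Integration by parts shows that $F(y)=(ye)^{-1}\widehat\Omega_b(h/ye)$ satisfies
\[
|F(y)|+D_1|F'(y)|\ll H_0^{-1}(1+H/H_0)^{-3}\cL^{O(1)}\qquad(D_1\le y\le2D_1).
\]
Writing $F(d')=F(D_1)+\int_{D_1}^{d'}F'(y)\,dy$, we reduce to coefficients of this size which do not depend on $d'$.

The frequencies $hb^2/e$ are $O(D_1H/H_0)$. On writing $b=eb_1$, the number of pairs $(h,b),(h',b')$ with equal frequency is $\ll\sum_{h,b_1}\tau(hb_1^2)\ll HX^{1/4}e^{-1}\cL^2\log2H$. By Cauchy's inequality and \eqref{roots}, these ranges contribute
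\[
\ll\tau(e)^2\cL^{O(1)}\frac{D_1}{H_0}\Bigl(1+\frac H{H_0}\Bigr)^{-5/2}\Bigl(\frac{HX^{1/4}\log2H}e\Bigr)^{1/2}.
\]
The sum over dyadic $H$ is $\ll\tau(e)^2e^{-1}D_1^{1/2}X^{3/8}\cL^{O(1)}$. Now sum over $D_1$ and $e$.
\end{proof}

\section{Type II estimates: counting lemmas}\label{prelim}

Let $z$ be primitive and $z\wedge w\ne0$. Completing $z$ to a basis shows that there is a unique class $c(z,w)$ modulo $z\wedge w$ with
\[
w\equiv c(z,w)z\pmod{z\wedge w}.
\]
It is a unit if $w$ is primitive. For $z_1,z_2\in\cZ$ with $z_1\ne\pm z_2$ and $w\in\bZ^2$ we always write
\[
\Delta=z_1\wedge z_2,\qquad c=c(z_1,z_2),\qquad\ell=(\ell_1,\ell_2)=(w\wedge z_1,w\wedge z_2).
\]
Thus $0<|\Delta|\le N$ and
\begin{equation}\label{cramer}
\Delta w=\ell_2z_1-\ell_1z_2.
\end{equation}
The map $w\mapsto\ell$ has determinant $\pm\Delta$ and takes values in the lattice
\[
\Gamma=\{\ell\in\bZ^2:\ell_2\equiv c\ell_1\ (\mathrm{mod}\ \Delta)\},
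\]
which has index $|\Delta|$. It is therefore a bijection onto $\Gamma$. Let $R\le S\le R^3$ and $H=2RS$, so that $|\ell_i|\le H$ when $|w|\le2S$.

\begin{lemma}\label{count}
There are $O(N/|\Delta|)$ pairs $(z_1,z_2)$ with given $\Delta$ and $c$. There are $O(H/|\ell|)$ triples $(w,z_1,z_2)$ with $|w|\le2S$ and given $\Delta$, $c$ and $\ell\ne0$.
\end{lemma}

\begin{proof}
A symmetric convex body of area $V$ contains $O(V/|\Delta|)$ bases of $\Gamma$. Indeed, if it contains one, then it contains $O(V/|\Delta|)$ points of $\Gamma$ by Pick's theorem. Order each basis $x,y$ so that $y$ is no longer than $x$ in the norm defined by the body. Given $x$, the vector $y$ lies in one of two cosets of $\bZ x$, so there are at most six choices for it.

The pair $(z_1,z_2)$ is determined by the images $x,y$ of the unit vectors under $w\mapsto\ell$. These form a basis of $\Gamma$ in the disc of radius $2R$, which proves the first claim. For the second, $\ell=w_1x+w_2y$ gives $|x\wedge\ell|,|y\wedge\ell|\le2S|\Delta|$. So the basis lies in a strip which meets the disc in area $O(H|\Delta|/|\ell|)$.
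\end{proof}

In particular there are $O(N)$ pairs with given $\Delta$. Combining the lemma with Cauchy's inequality and orthogonality in $c$, we obtain for $m\mid\Delta$ and any complex $u_\chi$
\begin{equation}\label{L2}
\sum_{z_1\wedge z_2=\Delta}\Bigl|\sum_{\chi\,(\mathrm{mod}\ m)}u_\chi\chi(c)\Bigr|\ll N\Bigl(\sum_\chi|u_\chi|^2\Bigr)^{1/2}.
\end{equation}

Given a triple, write $|\Delta|=nm$, where $n$ is the largest divisor of $\Delta$ composed of primes dividing $2\ell_1$. Call the triple \emph{$W$-exceptional} if $|w|\le2S$, $\ell_1\ell_2\ne0$, and either $|\Delta|\le2N/W$ or $n>W$.

\begin{lemma}\label{exc}
Let $W\ge1$. Summing over the $W$-exceptional triples, we have
\[
\sum\one_{\ell_1,\ell_2\text{ squares}}\ll NH\cL^2W^{-1/4},\qquad
\sum\tau(\ell_1)\tau(\ell_2)\ll NH^2\cL^2W^{-1/4}.
\]
\end{lemma}

\begin{proof}
Put $G=H$ in the first case and $G=H^2$ in the second. Fix $\Delta$ and $\delta=(\ell_1,\Delta)$. Then $\delta\mid\ell_2$, and each $\ell$ allows at most $\delta$ values of $c$. Let $\delta_*\le\delta$ be least with $\delta\mid\delta_*^2$. The multiples of $\delta$ up to $x$ include at most $\sqrt x/\delta_*$ squares, and $\tau$ has sum $O(\tau(\delta)x\cL/\delta)$ over them. By Lemma \ref{count} and a dyadic division of $|\ell|$, the pair $(\Delta,\delta)$ contributes $O(G\cL^2\tau(\delta)^2\delta/\delta_*^2)$.

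Let $j(n)$ be the sum of $\tau(\delta)^2\delta/\delta_*^2$ over those $\delta\mid n$ which are divisible by every odd prime factor of $n$. This function is multiplicative, with $j(p)=4/p$ for odd $p$ and $j(p^k)\le(k+1)^3$ always. Hence $\sum j(n)n^{-3/4}$ converges. As $n\mid\Delta$, the total is
\[
\ll G\cL^2\Bigl(\frac NW\sum_n\frac{j(n)}n+N\sum_{n>W}\frac{j(n)}n\Bigr)\ll NG\cL^2W^{-1/4}.\qedhere
\]
\end{proof}

The remaining triples are detected by characters. Given $z_1,z_2$ and $n$, a vector $\ell\in\bZ^2$ comes from a triple with this value of $n$ if and only if
\begin{equation}\label{local}
|\Delta|=nm\ \text{ with }(m,2n)=1,\qquad p\mid n\Rightarrow p\mid2\ell_1,\qquad\ell_2\equiv c\ell_1\ (\mathrm{mod}\ n),
\end{equation}
and the expression
\begin{equation}\label{orth}
\frac1{\varphi(m)}\sum_{\chi\,(\mathrm{mod}\ m)}\chi(c)\chi(\ell_1)\overline\chi(\ell_2)
\end{equation}
is $1$ rather than $0$. The conditions \eqref{local} depend only on $z_1,z_2,\ell$ modulo $2n^2$.

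From now on $\Phi:\bR^2\to[0,1]$ is a fixed smooth function, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

\section{Proof of Proposition \ref{det}: reduction to real characters}\label{reduce}

For even $q$ put
\[
\mathcal K_q(z_1,z_2)=\sum_{d\mid\Delta,\ (d,q)=1}\mu^2(d)\js cd.
\]
In this section we deduce Proposition \ref{det} from the following estimate.

\begin{proposition}\label{quad}
For every $A$ there is a $B$ such that, for even $q\le\cL^A$ and $|\beta_1|,|\beta_2|\le1$ supported on $\cZ$,
\[
\sum_{z_1\ne\pm z_2}\beta_1(z_1)\beta_2(z_2)\mathcal K_q(z_1,z_2)\ll N^2\bigl(\cL^{-A}+\cL^B\|\beta_2\|_{\cL^B}\bigr).
\]
\end{proposition}

Note that $R^3S\asymp NH$. Majorize the condition $|w|\le S$ in Proposition \ref{det} by $\Phi(w/S)$ and expand the square. Given $z$ and $w\wedge z$ there are $O(S/|z|)$ choices of $w$. So the terms $z_1=\pm z_2$ contribute $O(H^{3/2})$, which is $O(NH\cL^{-B/2})$.

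Put $W=\cL^{4A+8}$. Fix a smooth $\eta:\bR\to[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. By Lemma \ref{exc} we may insert the factor $\eta(\Delta W/N)$ and assume $n\le W$. Fix $n$, and fix classes of $z_1,z_2,\ell$ modulo $2n^2$ satisfying \eqref{local}. Change variables from $w$ to $\ell=(k_1^2,k_2^2)$ and insert \eqref{orth}. By \eqref{cramer},
\[
\Phi(w/S)\,\eta(\Delta W/N)\,N/|\Delta|
\]
is a tame function of $(\ell/H,z_1/R,z_2/R)$, and we separate variables in it. This leaves sums $(n/N)\Sigma$, where
\[
\Sigma=\sum_{z_1\ne\pm z_2}\beta_1(z_1)\beta_2(z_2)\frac m{\varphi(m)}\sum_{\chi\,(\mathrm{mod}\ m)}\chi(c)G_1(\chi^2)\overline{G_2(\chi^2)},\qquad
G_i(\psi)=\sum_{k\le\sqrt H}\gamma_i(k)\psi(k).
\]
Here $m=|\Delta|/n$ is odd, $|\gamma_i|\le1$, and $\beta_1,\beta_2$ arise from $\beta,\overline\beta$ as in \eqref{stable}. By \eqref{sep} and \eqref{stable}, it suffices to find for each $A'$ a $B'$ such that
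\begin{equation}\label{sigma}
\Sigma\ll N^2H\bigl(\cL^{-A'}+\cL^{B'}\|\beta_2\|_{\cL^{B'}}\bigr)\qquad\text{whenever }N\le H\cL^{-B'}.
\end{equation}
Put $Q=\cL^{2A'+6}$.

\subsection{Characters whose square has large conductor}

Consider the $\chi$ for which $\chi^2$ has conductor exceeding $Q$. A character modulo the odd number $m$ has at most $\tau(m)$ square roots. By \eqref{L2} and Cauchy's inequality these $\chi$ contribute
\[
\ll N^2\Bigl(\sum_{m\le N}\frac{\tau(m)}{\varphi(m)}\Bigr)^{1/2}\Bigl(\sum_{m\le N}\frac1{\varphi(m)}\sum_{\substack{\psi\,(\mathrm{mod}\ m)\\\operatorname{cond}\psi>Q}}|G_1(\psi)G_2(\psi)|^2\Bigr)^{1/2}.
\]
If $m=qe$ and $\psi$ is induced by a primitive $\psi^*$ modulo $q$, then
\[
G_1(\psi)G_2(\psi)=\sum_{k\le H,\ (k,e)=1}(\gamma_1*\gamma_2)(k)\psi^*(k).
\]
Use $\varphi(m)\ge\varphi(q)\varphi(e)$, and for each $e$ apply the multiplicative large sieve \cite[Theorem 7.13]{IK} on dyadic ranges of $q$. The sum in the second bracket is $O((N+H/Q)H\cL^4)$. The contribution to $\Sigma$ is thus $O(N^2H\cL^3(N/H+1/Q)^{1/2})$, as required.

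\subsection{The remaining characters}

Squaring preserves the conductor of a character modulo an odd prime power, unless that character is the Legendre symbol. So each remaining $\chi$ is induced by a unique product $\psi\cdot(\frac\cdot d)$, where $\psi$ and $\psi^2$ are both primitive modulo some $q\le Q$, and $d$ is square-free with $(d,q)=1$ and $dq\mid m$. Conversely every such product occurs. There are at most $Q^2$ characters $\psi$, and each contributes to $\Sigma$ at most
\[
\sum_{k_1,k_2\le\sqrt H}\Bigl|\sum_{z_1\ne\pm z_2,\ q\mid m}\beta_1(z_1)\beta_2(z_2)\psi(c)\frac m{\varphi(m)}\one_{(m,k_1k_2)=1}\mathcal K_{2nq}(z_1,z_2)\Bigr|.
\]
Write $\one_{(m,k)=1}m/\varphi(m)=\sum_{t\mid m}j_k(t)$. Here $j_k$ is multiplicative and supported on square-free numbers, with $j_k(p)=-1$ for $p\mid k$ and $j_k(p)=1/(p-1)$ otherwise. Thus
\[
\sum_{k_1,k_2}|j_{k_1k_2}(t)|\le\sum_{t_0t_1t_2=t}\frac H{\varphi(t_0)t_1t_2}\le\frac{H\tau_3(t)}{\varphi(t)}.
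\]
Since $|\mathcal K_{2nq}|\le\tau(m)$, the terms $t>T$ contribute in all
\[
\ll Q^2NH\sum_{t>T}\frac{\tau_3(t)}{\varphi(t)}\sum_{m\le N,\ t\mid m}\tau(m)\ll Q^2N^2H\cL T^{-1/2}.
\]
This is acceptable for $T=Q^4\cL^{2A'+2}$. For $t\le T$, the factor $\one_{q\mid m}\one_{t\mid m}\psi(c)$ depends only on $z_1,z_2$ modulo $nqt$. Split into these classes and apply Proposition \ref{quad} with a sufficiently large exponent. This proves \eqref{sigma}, and with it Proposition \ref{det}.

\section{Proof of Proposition \ref{quad}}\label{real}

\subsection{Two lemmas on quadratic symbols}

The first is a standard bilinear estimate, of a kind going back to Heilbronn \cite{Heil}.

\begin{lemma}\label{osc}
Let $F=\bQ$ or $K$. Let $\fu$ run over the ideals of $F$ of odd norm at most $U$, and let $v$ run over the non-zero integers of $F$ whose conjugates have modulus at most $V^{1/[F:\bQ]}$. Suppose that $1\le U,V\le X^3$, that $|y(v)|\le1$, and that $V^k\ge U^6$ for a positive integer $k$. Then
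\[
\sum_\fu\Bigl|\sum_vy(v)\js v\fu\Bigr|\ll_kU^{1-1/(2k)}V\cL^{O_k(1)}.
\]
In particular, for $|x_d|,|y_e|\le1$ and $1\le D,E\le X^3$,
\begin{equation}\label{heil}
\sum_{d\le D,\ d\text{ odd}}\ \sum_{e\le E}x_dy_e\js ed\ll DE\min(D,E)^{-1/12}\cL^C.
\end{equation}
\end{lemma}

\begin{proof}
The $k$th power of the inner sum is $\sum_xy_k(x)(\frac x\fu)$, where $x$ lies in the range corresponding to $V^k$. A principal ideal has $O(\cL)$ generators among the $v$, and $O_k(\cL)$ among the $x$. So the mean square of the divisor function gives $\sum|y_k(x)|^2\ll V^k\cL^{O_k(1)}$. By H\"older's inequality in $\fu$ and Cauchy's in $x$, the $2k$th power of our sum is
\[
\ll U^{2k-2}V^k\cL^{O_k(1)}\sum_{\fu_1,\fu_2}\Bigl|\sum_x\js x{\fu_1\fu_2}\Bigr|.
\]
There are $O(U\cL)$ pairs with $\fu_1\fu_2$ a square, each giving $O(V^k)$. For the others the symbol has mean zero and is periodic modulo an integer at most $U^2$, so the inner sum is $O(U^2V^{k/2})$. Since $U^4V^{k/2}\le UV^k$, the first claim follows.

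If $D\le E$, then \eqref{heil} is the case $k=6$. Otherwise write $e=2^je'$ with $e'$ odd, fix $d,e'$ modulo $4$, and exchange their roles by quadratic reciprocity. The resulting bounds $O(D(E/2^j)^{11/12}\cL^C)$ may be summed over $j$.
\end{proof}

For independent primitive vectors put
\[
J(z_1,z_2)=\js{c(z_1,z_2)}{z_1\wedge z_2}.
\]
This is symmetric in $z_1,z_2$, and $[z]=J((1,0),z)$. The next lemma is an invariant form of the factorization found in \cite[\S17]{FI1}. It is close to Kubota's theorem \cite{Kub} that the residue symbol defines a character of a congruence group.

\begin{lemma}\label{cocycle}
Let $z_0,z_1,z_2$ be primitive and pairwise independent. Then $J(z_1,z_2)J(z_2,z_0)J(z_0,z_1)$ depends only on the types of the three determinants. In particular, if $z_i=(r_i,s_i)$ and $s_1s_2\ne0$, then
\[
J(z_1,z_2)=\pm[z_1][z_2],
\]
with a sign depending only on the types of $s_1$, $s_2$ and $z_1\wedge z_2$.
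\end{lemma}

\begin{proof}
Write $z_1\wedge z_2$, $z_2\wedge z_0$, $z_0\wedge z_1$ as $\delta n_0$, $\delta n_1$, $\delta n_2$, where $\delta$ is their greatest common divisor. Then $n_0z_0+n_1z_1+n_2z_2=0$. As the vectors are primitive, the $n_i$ are pairwise coprime.

The product $c(z_1,z_2)c(z_2,z_0)c(z_0,z_1)$ is $1$ modulo $\delta$, so the three symbols to the modulus $\delta$ cancel. The linear relation gives $n_2c(z_1,z_2)\equiv-n_1\pmod{n_0}$, and likewise cyclically. With $x=-n_0n_1$ and $y=-n_0n_2$, our product is therefore
\[
\js{-n_1n_2}{n_0}\js{-n_2n_0}{n_1}\js{-n_0n_1}{n_2}=\prod_{p\text{ odd}}(x,y)_p=(x,y)_2(x,y)_\infty.
\]
The first equality is the evaluation of the Hilbert symbol at odd primes, using $(x,y)_p=(x,-xy)_p$ when $p\mid n_0$. The second is Hilbert reciprocity. Finally, multiplying $x$ and $y$ by $\delta^2$ does not change the right side.
\end{proof}

We now prove Proposition \ref{quad}. In $\mathcal K_q$ write $|\Delta|=de$, and let $Y$ be a large power of $\cL$, to be fixed in the next subsection.

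\subsection{Both $d$ and $e$ large}

Consider $d,e>Y$. Divide into ranges $D<d\le2D$ and $E<e\le2E$, with $D,E\ge Y$ and $DE\le N$. For $z\in\cZ$ and any $w\in\bZ^2$ put
\[
\mathcal M(z,w)=\sum_{de=|w\wedge z|,\ (d,q)=1}\mu^2(d)\js{c(z,w)}d,
\]
with $d,e$ in these ranges. By Cauchy's inequality it suffices to prove that
\begin{equation}\label{second}
\sum_w\Phi(w/R)\Bigl|\sum_z\beta_1(z)\mathcal M(z,w)\Bigr|^2\ll N^3\cL^{-2A-4}.
\end{equation}
Expand the square and use Section \ref{prelim} with $S=R$. The terms $z_1=\pm z_2$ give $O(N^{2+\ep})$. By Lemma \ref{exc} we may discard the $W$-exceptional triples, where now $W=\cL^{8A+24}$.

Fix $n\le W$. In $\mathcal M(z_i,w)$ write $d=n_id_i$ with $n_i=(d,n)$, so that $\ell_i=\pm n_id_ie_i$. Since $d$ is square-free and $(\ell_i,m)=1$, we have $(d_i,\Delta)=1$. Fix the two signs, the $n_i$, and the classes of the $d_i$ and $e_i$ modulo $4n^2$. There are $O(W^C)$ choices in all.

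For a given pair $z_1,z_2$ the conditions \eqref{local} now hold or fail identically. Also $w$ is determined modulo $n$ by \eqref{cramer}, so the symbols to the moduli $n_i$ are constant. The other two symbols can be read off from \eqref{cramer}:
\[
\js{c(z_1,w)}{d_1}\js{c(z_2,w)}{d_2}=\js{\Delta\ell_2}{d_1}\js{-\Delta\ell_1}{d_2}
=\pm\one_{(d_1,d_2)=1}\js{\Delta n_2}{d_1}\js{\Delta n_1}{d_2}\js{e_2}{d_1}\js{e_1}{d_2}.
\]
The sign is constant, by quadratic reciprocity.

Insert \eqref{orth}. Since $|\Delta|>N/W$, the weight $\Phi(w/R)$ is a tame function of the four variables $n_id_i/D$ and $e_i/E$, uniformly in $z_1,z_2$. Separate these variables and take absolute values for each pair $z_1,z_2$. At the cost of a factor $\cL^{O(1)}$ independent of $Y$, we are left with
\begin{equation}\label{left}
\sum_{|\Delta|=nm\le N}\frac1{\varphi(m)}\sum_{z_1\wedge z_2=\Delta}\Bigl|\sum_{\chi\,(\mathrm{mod}\ m)}u_\chi\chi(c)\Bigr|,
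\end{equation}
where $u_\chi$ depends on $z_1,z_2$ only through $\Delta$. Remove the condition $(d_1,d_2)=1$ by M\"obius inversion, and group $d_1$ with $e_2$ and $d_2$ with $e_1$. Then $|u_\chi|\le\sum_t|U_t(\chi)U_t'(\overline\chi)|$, where $U_t$ and $U_t'$ both have the shape
\[
\sum_{d\le2D,\ t\mid d}\ \sum_{e\le2E}x_dy_e\,\chi(d)\overline\chi(e)\js ed.
\]
Here $d$ is odd, and $|x_d|,|y_e|\le1$ do not depend on $\chi$.

We bound one factor pointwise and the other in mean square. By the trivial bound and \eqref{heil},
\[
U_t(\chi)\ll N\min(1/t,\sigma),\qquad\sigma=Y^{-1/12}\cL^C.
\]
By orthogonality, $\sum_\chi|U_t'(\chi)|^2$ is at most $m$ times the number of solutions of $(d/t)e'\equiv(d'/t)e\pmod m$. Both sides of this congruence are at most $4N/t$, so
\[
\sum_\chi|U_t'(\chi)|^2\ll(m+N/t)\sum_{k\le4N/t}\tau(k)^2\ll N^2\cL^3/t.
\]
Minkowski's inequality now gives
\[
\Bigl(\sum_\chi|u_\chi|^2\Bigr)^{1/2}\ll N^2\cL^2\sum_tt^{-1/2}\min(1/t,\sigma)\ll N^2\cL^2\sigma^{1/2}.
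\]
By \eqref{L2}, the sum \eqref{left} is $O(N^3\cL^3\sigma^{1/2})$. This proves \eqref{second} if $Y$ is a sufficiently large power of $\cL$.

\subsection{Small $d$}

Fix $d\le Y$ and $z_1$. The function $\one_{d\mid\Delta}(\frac cd)$ depends only on $z_2$ modulo $d$. These terms therefore contribute $O(Y^3N^2\|\beta_2\|_Y+YN)$, where the last term allows for $z_2=\pm z_1$.

\subsection{Small $e$}

The terms with $d,e\le Y$ contribute $O(NY^2)$, so it remains to treat $e\le Y$ with $d$ unrestricted. Let $T\asymp Y\cL^A$ be a power of $2$. Discard the pairs with $s_1=0$ or $T\mid s_2$. Then replace $\mu^2(d)$ by $\sum_{t^2\mid d,\,t\le T}\mu(t)$. Each step costs $O(N^2/T)$ for each $e$, which is acceptable. By Lemma \ref{cocycle},
\[
\js cd=\js ceJ(z_1,z_2)=\pm\js ce[z_1][z_2].
\]
Fix $z_1$, $e$ and $t$. Divide the $z_2$ into cells according to their class modulo $8qet^2T$ and the signs of $s_2$ and $\Delta$. On each cell the conditions $et^2\mid\Delta$ and $(\Delta/e,q)=1$ hold or fail identically. When they hold, $(\frac ce)$ and the types of $s_2$ and $\Delta$ are constant, the last because $\Delta/e$ is odd. Each cell thus contributes at most $N\|\beta_2\|_{\cL^{O(1)}}$, and there are $\cL^{O(1)}$ cells. This completes the proof of Proposition \ref{quad}.

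\section{Character sums}\label{chars}

It remains to prove Proposition \ref{mob}. Let $\cC\subset\fa$ be a cell of modulus $q\ll\cL^A$ in the disc $|z|\le R$. After subdividing it we may assume that $q_0\mid q$, and that $\fn=z\fa^{-1}$ has norm coprime to $q_0$ throughout $\cC$.

\subsection{The M\"obius function on a cell}

This is the Siegel--Walfisz theorem for $K$, and we recall how it is derived. Let $\psi$ be a unitary Hecke character of $K$ with analytic conductor $\mathfrak C$. For each $\ep>0$ there is a $c_0=c_0(K,\ep)>0$ such that
\begin{equation}\label{zfr}
|L(\sigma,\psi)|\ge c_0\mathfrak C^{-\ep}\qquad\text{for }\sigma\ge1-c_0\mathfrak C^{-\ep}.
\end{equation}
This is classical; it is also the case of trivial representations in \cite[Theorem 1.1]{HT}. Twisting $\psi$ by $\Nm^{it}$ gives the corresponding bound off the real axis.

Suppose that $\mathfrak C$, the norm of the modulus of $\psi$, and a positive integer $k$ are all at most $\cL^{O(1)}$. The series $\sum\mu(k\Nm\fm)\psi(\fm)\Nm\fm^{-s}$ is $L(s,\psi)^{-1}$ times an Euler product which is $O(\cL^{O(1)})$ for $\Re s\ge3/4$. Apply Perron's formula, truncated at a large power of $\cL$, and move to $\Re s=1-\cL^{-1/2}$. For every $A'$ we get
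\begin{equation}\label{SW}
\sum_{\Nm\fm\le x}\mu(k\Nm\fm)\psi(\fm)\ll N\cL^{-A'}\qquad(x\ll N).
\end{equation}

Fix $z_0\in\cC$, and put $\fe=z_0\fa^{-1}+(q)$ and $\fq=q\fe^{-1}$. Then $\fm_0=z_0(\fa\fe)^{-1}$ is coprime to $\fq$. The congruence $z\equiv z_0\pmod{q\fa}$ says that $\fm=z(\fa\fe)^{-1}$ is integral and $z/z_0\equiv1\ (\mathrm{mod}^*\fq)$. With error $O(N\cL^{-A})$ we replace the convex set by a weight $F(z/R)$, where $F$ is tame and is supported where both conjugates have modulus between $\cL^{-A}$ and $O(1)$.

For given $\fm$, the element $z$ is determined up to a unit $\epsilon\equiv1\pmod\fq$. By Poisson summation, $\sum_\epsilon F(\epsilon x)$ is an integral of $\widehat F(\psi_\infty)\psi_\infty(x)$ over the characters of $(K\otimes\bR)^\times$ trivial on these units. The characters of frequency at most $T$ have measure $O(T^2)$ for $T\ge1$, and $\widehat F\ll\cL^{O(1)}(1+T)^{-3}$ at frequency $T$. So we may truncate the integral at frequency $\cL^{O(1)}$, with error $O(\cL^{-A})$ for each $\fm$.

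Each $\psi_\infty$ defines a character of the principal ideals $(\alpha)$ with $\alpha\equiv1\ (\mathrm{mod}^*\fq)$. Average $\psi(\fm)\overline\psi(\fm_0)$ over its extensions to Hecke characters $\psi$ modulo $\fq$. The result is $\psi_\infty(z/z_0)$ if $\fm$ arises from some $z$ as above, and $0$ otherwise. Thus \eqref{SW} with $k=\Nm\fe$ gives $\sum_{z\in\cC}\mu_\fa(z)\ll N\cL^{-A}$.

\subsection{The M\"obius function against the spin}

Suppose now that $s$ has constant type on $\cC$. We shall save a power of $R$ in $\sum_{z\in\cC}\mu_\fa(z)[z]$. If $[z]\ne0$, then no rational prime divides $\fn$, so $\mu(\Nm\fn)$ is the M\"obius function $\mu(\fn)$ of $K$. Put $Y=R^{1/100}$ and use Vaughan's identity for ideals,
\[
\mu=2\mu_{\le Y}-\mu_{\le Y}*\mu_{\le Y}*1+\mu_{>Y}*\mu_{>Y}*1,
\]
where the subscripts restrict the norm. The first term contributes $O(Y\cL)$.

\subsubsection*{Linear sums}
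For $\Nm\fd\le Y^2$, the $z\in\cC$ with $\fd\mid\fn$ form at most $Y^4$ cells of the even modulus $q'=q\Nm\fd$. On each of them the spin is identically $0$ or identically $(\frac rs)$. For fixed $s$, the variable $r$ runs over a progression of difference $q'$. If some prime $p\nmid q'$ divides $s$ to an odd power, the P\'olya--Vinogradov inequality bounds the sum over $r$ by $O(\sqrt{q'R}\,\cL)$. There are only $O(q'\sqrt R)$ other values of $s$. Each cell therefore gives $O(q'R^{3/2}\cL)$, and the second term contributes $O(Y^8R^{3/2+\ep})$.

\subsubsection*{Bilinear sums}
In the third term $\fn=\fu\fv$, with $\Nm\fu,\Nm\fv>Y$ and coefficients $O(R^\ep)$ on each factor. Restrict to $U<\Nm\fu\le2U$ and put $V=N/U$, so that $U,V\gg Y$. Fix the class of $\fv$ to be that of $\fb^{-1}$, where $\fb$ is one of our representatives. For each $\fu$ choose one $u$ with $\fu=u\fb\fa^{-1}$ and both conjugates of size $\asymp U^{1/2}$. Then $z=uv$, where $v\in\fb$, $\fv=v\fb^{-1}$ and $|v|\ll V^{1/2}$.

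Multiplication by $u$ maps $\fb$ into $\fa$ with determinant $\delta_u=\pm\Nm\fu$, and we fix the type of $\delta_u$. We may assume that $\Nm\fu$ is coprime to $q_0$, and that neither $\fu$ nor $\fv$ is divisible by a rational prime. Then $uv$ is primitive exactly when $v$ is coprime to the conjugate ideal $\overline\fu$.

Suppose first that $u$ and $v$ run independently over sets for which $uv\in\cC$ always. We claim that for $v_1\ne\pm v_2$,
\begin{equation}\label{twist}
[uv_1][uv_2]=\pm\js{v_1v_2}{\overline\fu},\qquad\text{with a sign independent of }u.
\end{equation}
Both sides vanish unless $uv_1$ and $uv_2$ are primitive. In that case put $c=c(uv_1,uv_2)$, a class modulo $uv_1\wedge uv_2=\delta_u(v_1\wedge v_2)$. Multiplying the congruence which defines $c(v_1,v_2)$ by $u$ shows that $c\equiv c(v_1,v_2)\pmod{v_1\wedge v_2}$. Also $u(v_2-cv_1)\in\fu\overline\fu\fa$, so $v_2\equiv cv_1\pmod{\overline\fu}$. The prime factors of $\overline\fu$ have degree one, whence
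\[
J(uv_1,uv_2)=J(v_1,v_2)\js c{\Nm\fu}=J(v_1,v_2)\js{v_1v_2}{\overline\fu}.
\]
Now \eqref{twist} follows from Lemma \ref{cocycle}, since none of the three types involved depends on $u$.

Let $|y(v)|\le1$. Expand the square below, fix $v_1$, and apply \eqref{twist} and Lemma \ref{osc} with $k=1200$:
\[
\sum_u\Bigl|\sum_vy(v)[uv]\Bigr|^2\ll UV+U^{1-1/2400}V^2\cL^C.
\]
By Cauchy's inequality, the bilinear sum over such a pair of sets is $O(NR^{-\sigma})$ for an absolute constant $0<\sigma<1$.

In general, fix $u$ and $v$ modulo $q$, and divide their ranges into squares of sides $\eta U^{1/2}$ and $\eta V^{1/2}$, where $\eta=R^{-\sigma/5}$. This gives $O(q^4\eta^{-4})$ pairs of sets. The last bound applies to those whose products all lie in $\cC$. If a pair has products both in and outside $\cC$, then all its products are within $O(\eta R)$ of the boundary of the convex set. There are $O(\eta N)$ such $z$, each with $O(R^\ep)$ factorizations. The third term therefore contributes $O(NR^{-\sigma/5+\ep})$.

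This proves Proposition \ref{mob}, and completes the proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}.

\end{document}
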